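\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{\mathrm{op}}

\title[Hyperbolic manifolds with rigid K\"ahler metrics]{Hyperbolic submanifolds of Abelian varieties with no quasi-negatively curved K\"ahler metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Abelian variety $A$ of large dimension contains smooth ample divisors on which each K\"ahler metric of nonpositive holomorphic sectional curvature is induced by a flat metric of $A$. In particular, no K\"ahler metric on them has quasi-negative holomorphic sectional curvature. These manifolds are canonically polarised and have nonpositive bisectional curvature. If $A$ is simple, they are also hyperbolic and carry negatively curved Finsler metrics. The theorem of Diverio and Trapani thus has no converse, even among hyperbolic manifolds of nonpositive curvature. In the opposite direction, we show that the non-hyperbolic submanifolds of Abelian varieties constructed by Broder and Campana do carry K\"ahler metrics of quasi-negative holomorphic sectional curvature, which answers a question of theirs.
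\end{abstract}

\maketitle

\section{Definitions, Terminology}

We work over $\C$. If $h$ is a Hermitian metric and $v$ a tangent vector, extended as a constant field in some holomorphic chart, we put
\begin{equation}\label{curv}
R^h(v):=-\partial_v\bar\partial_v\,h(v,\bar v)+|(\partial_vh)(v,\cdot)|_h^2 .
\end{equation}
The holomorphic sectional curvature is $\mathrm{HSC}(v)=R^h(v)/|v|_h^4$. It is \emph{quasi-negative} if it is nonpositive everywhere, and negative in all directions at some point.

A \emph{flat metric} on an Abelian variety $A=\C^m/\Gamma$ is a translation invariant Hermitian metric. Let $X\subset A$ be a submanifold, $g$ the induced metric, and $q:\mathrm{Sym}^2T_X\to N_X$ the second fundamental form. The Gauss equation gives $R^g(v)=-|q(v,v)|^2$. The vector $v$ is \emph{asymptotic} if $q(v,v)=0$. This does not depend on the flat metric: it means that some curve in $X$ has the same $2$-jet as $t\mapsto x+tv$. We call such $2$-jets \emph{straight}.

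For a symmetric bilinear form on a Hermitian space, $\|\cdot\|$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\op}$ the operator norm.

\begin{definition}
A smooth $n$-dimensional divisor in an Abelian variety with a flat metric is \emph{spread} if $0<\|q\|_{\op}\le n^{-1/4}\|q\|$ at each of its points.
\end{definition}

In \S\ref{s3} and \S\ref{s4}, the letters $c$ and $C$ denote positive absolute constants.

\section{Statements}

A compact K\"ahler manifold of negative holomorphic sectional curvature is canonically polarised \cite{WY,TY}, and quasi-negative curvature is enough \cite{DT}. Since nonpositive curvature allows tori, one would like to know whether tori are the only obstruction to making it negative somewhere (see \cite{HLWZ} for the structure theory in this direction).

Broder and Campana \cite[\S6]{BC} meet this problem for submanifolds of Abelian varieties. Their examples are canonically polarised, with nonpositive bisectional curvature and a quasi-negatively curved Finsler metric. They ask whether a K\"ahler or Hermitian metric of quasi-negative curvature exists on them. Our main result is a rigidity theorem which shows that these properties never suffice to guarantee a K\"ahler one in large dimension.

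\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Let $A$ be an Abelian variety of dimension $n+1$, with $n\ge n_0$, and let $L$ be ample on $A$. For every large $k$, the system $|kL|$ contains a nonempty open set, for the metric topology, of smooth divisors $X$ such that, for any K\"ahler metric $h$ on $X$, the following are equivalent:
\begin{itemize}
\item[(I)] $h$ has nonpositive holomorphic sectional curvature.
\item[(II)] $h$ is the restriction of a flat metric of $A$.
\end{itemize}
\end{theorem}

The proof splits into two independent statements.

\begin{theorem}\label{rigid}
If $n$ is large enough, (I) and (II) are equivalent on every spread ample divisor of dimension $n$.
\end{theorem}

\begin{theorem}\label{exist}
If $n$ is large enough, and $k$ is large in terms of $(A,L)$, then $|kL|$ contains a nonempty open set of smooth divisors which are spread for the flat metric in $c_1(L)$.
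\end{theorem}

From Theorem \ref{main} we get:

\begin{corollary}\label{cor}
Let $X$ be as in Theorem \ref{main}, with $A$ simple. Then:

1. $X$ is Kobayashi hyperbolic and canonically polarised. It has a K\"ahler metric of nonpositive bisectional curvature, and a strongly convex Finsler metric of negative holomorphic sectional curvature.

2. $X$ has no K\"ahler metric of quasi-negative holomorphic sectional curvature.

3. Every holomorphic map from $X$ to a K\"ahler manifold of negative holomorphic sectional curvature is constant.
\end{corollary}

Kobayashi \cite{Ko} asked whether compact hyperbolic manifolds carry metrics of negative holomorphic sectional curvature. Demailly \cite[\S8]{De} showed that they need not. His obstruction is a very singular curve. It excludes negatively curved Finsler metrics as well, and says nothing about the curvature away from that curve. In Corollary \ref{cor} this obstruction is absent, and yet negativity fails at every point.

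Rigidity statements of the form of Theorem \ref{main} go back to Mok \cite{Mok}, for irreducible Hermitian locally symmetric spaces of rank at least two. We borrow his idea of integrating over the directions of zero curvature. There is no symmetry here to provide the measure, and its construction is the main point (Lemma \ref{average}). Small codimension matters: Mohsen \cite{Moh} constructed negatively curved complete intersections of large codimension in any projective manifold.

\medskip

{\bf Non-hyperbolic examples.} For the manifolds of \cite{BC} themselves, the answer to the question raised there is positive. Their construction is recalled in \S\ref{s5}. It involves a generic projective transformation.

\begin{theorem}\label{ex}
Let $V\subset\PP^N$ be any simple Abelian variety, $A$ a simple Abelian variety of dimension $N+1$, and $X\subset A\times V$ the canonically polarised manifold of \cite[\S5]{BC}, whose exceptional locus is a union of copies of $V$. Every flat metric of $A\times V$ induces on $X$ a K\"ahler metric whose holomorphic sectional curvature is nonpositive, and negative on a dense Zariski open set.
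\end{theorem}

The earlier non-hyperbolic manifolds of quasi-negative curvature discussed in \cite{BC} are toroidal compactifications of ball quotients \cite{Sa}. By Corollary \ref{cor} and Theorem \ref{ex}, hyperbolicity and the existence of a quasi-negatively curved K\"ahler metric are independent properties of submanifolds of Abelian varieties.

\medskip

{\bf What is not proved.} We make no progress on the conjectures assumed in the main theorem of \cite{BC}, on rational curves in Calabi--Yau varieties and on entire curves in varieties of general type. Theorem \ref{main} does not cover Hermitian metrics, and we have not computed $n_0$.

\section{Proof of Theorem \ref{rigid}.}\label{s3}

That (II) implies (I) is the Gauss equation. For the converse we average over asymptotic vectors. The next lemma says that the orthogonal projector onto $\ker q\subset \mathrm{Sym}^2T_{X,x}$ is the covariance of $v\otimes v$ for some random asymptotic vector $v$.

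\begin{lemma}\label{average}
Let $n$ be large, and let $0\le\lambda_j\le n^{-1/4}$ for $1\le j\le n$, with $\sum\lambda_j^2=1$. There is a random vector $v\in\C^n$ such that $\sum\lambda_jv_j^2=0$ almost surely, and
\begin{equation}\label{mom}
\E(v_iv_k\bar v_j\bar v_l)=\tfrac12(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk})-\lambda_i\lambda_j\delta_{ik}\delta_{jl}.
\end{equation}
\end{lemma}

\begin{proof}
It is enough to find a random $u\in\mathbf R^n$ with
\begin{equation}\label{u}
\sum\lambda_ju_j=0,\qquad \E(u_ju_k)=\delta_{jk}-\lambda_j\lambda_k,\qquad \E|u_ju_k|=\tfrac12\quad(j\ne k).
\end{equation}
Indeed, let $v_j$ be a complex square root of $u_j$, multiplied by an independent uniform sign. The left side of \eqref{mom} then vanishes unless each index occurs an even number of times, and the remaining cases are given by \eqref{u}.

Put $a_j=\lambda_j^2$ and $b_j=a_j/(1-a_j)$. Let $\theta=(\theta_{jk})_{j\neq k}$ be real symmetric, with $|\theta_{jk}|\le n^{-2}$. Define a matrix $\Sigma$ by
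\[
\Sigma_{jj}=\log\big(2(1-a_j)^2\big),\qquad \Sigma_{jk}=\theta_{jk}-\log(1+b_jb_k)\quad(j\ne k).
\]
Its diagonal entries are close to $\log 2$. Its off-diagonal part has Hilbert--Schmidt norm at most $n^{-1}+\sum b_j^2\le Cn^{-1/2}$. So $\Sigma$ is the covariance of a centred real Gaussian vector $G$. The positive variables $r_j=\exp(G_j-\Sigma_{jj})$ satisfy
\begin{equation}\label{r}
\E r_j^2=1,\qquad \E(r_jr_k)=\frac{e^{\theta_{jk}}}{2(1-a_j-a_k+2a_ja_k)}\quad(j\ne k).
\end{equation}
Take independent uniform signs $\varepsilon_j$, independent of $G$, and set
\[
S=\sum\lambda_i\varepsilon_ir_i,\qquad u_j=\varepsilon_jr_j-\lambda_jS.
\]
The first two conditions of \eqref{u} hold for every $\theta$. We adjust $\theta$ to get the third.

For $j\ne k$, averaging first over the signs and then using \eqref{r} gives
\begin{align*}
\E(\varepsilon_ju_j\,\varepsilon_ku_k)&=\E\big[(r_j-\lambda_j\varepsilon_jS)(r_k-\lambda_k\varepsilon_kS)\big]\\
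&=(1-a_j-a_k+2a_ja_k)\,\E(r_jr_k)=\tfrac12e^{\theta_{jk}}.
\end{align*}
Now $\varepsilon_ju_j=|u_j|$ unless $|S|/r_j>n^{1/4}$. Each moment of $r_j^{\pm1}$ is bounded independently of $n$, $\lambda$ and $\theta$. By the inequalities of Khintchine and Minkowski, so is each moment of $S$, and hence of $u_j$ and $S/r_j$. Thus $|S|/r_j>n^{1/4}$ has probability at most $Cn^{-8}$. By Cauchy--Schwarz,
\[
\E|u_ju_k|=\tfrac12e^{\theta_{jk}}+e_{jk}(\theta),\qquad |e_{jk}(\theta)|\le Cn^{-4},
\]
with $e_{jk}$ continuous. The map $\theta\mapsto(\log(1-2e_{jk}(\theta)))$ sends the cube $|\theta_{jk}|\le n^{-2}$ into itself. By Brouwer's theorem it has a fixed point, and there \eqref{u} holds.
\end{proof}

Let now $X\subset A=\C^{n+1}/\Gamma$ be a smooth divisor. Let $g$ be the induced metric, $\nabla$ its connection, and $\Delta=\nabla_{\bar i}\nabla_i$. We use unitary frames and sum over repeated indices. The curvature of $g$ is $R_{i\bar jk\bar l}=-Q_{i\bar jk\bar l}$, where $Q_{i\bar jk\bar l}=q_{ik}\overline{q_{jl}}$. Put $\rho_{k\bar l}=Q_{i\bar ik\bar l}$ and $\sigma=\rho_{k\bar k}=\|q\|^2$. At any given point there is a unitary frame in which $q$ is diagonal with entries $\mu_j\ge0$. To a K\"ahler metric $h$ we attach the smooth function
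\[
\Phi_h=\frac\sigma2\big(\nabla_{\bar i}\nabla_ih_{k\bar k}+\nabla_{\bar k}\nabla_ih_{k\bar i}\big)-Q_{j\bar il\bar k}\nabla_{\bar j}\nabla_ih_{k\bar l}.
\]
The following identity is suggested by linearising the Chern--Weil formula for $c_1^2-c_2$, a class which vanishes on $X$.

\begin{lemma}\label{int}
$\int_X\Phi_h\,dV_g=0$.
\end{lemma}

\begin{proof}
Put $\tau=h_{k\bar k}$. Since $h$ is K\"ahler, $\nabla_ih_{k\bar l}=\nabla_kh_{i\bar l}$ and $\nabla_{\bar i}h_{i\bar l}=\nabla_{\bar l}\tau$. So the first term of $\Phi_h$ is $\sigma\Delta\tau$. The Bianchi identity gives $\nabla_{\bar j}Q_{j\bar il\bar k}=\nabla_{\bar i}\rho_{l\bar k}$. Hence the integral of the second term is
\[
\int\nabla_{\bar i}\rho_{l\bar k}\,\nabla_kh_{i\bar l}=-\int\rho_{l\bar k}\nabla_{\bar i}\nabla_kh_{i\bar l}.
\]
Commuting the derivatives, we get
\[
\nabla_{\bar i}\nabla_kh_{i\bar l}=\nabla_k\nabla_{\bar l}\tau-\rho_{k\bar p}h_{p\bar l}+Q_{k\bar ip\bar l}h_{i\bar p}.
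\]
After contraction with $\rho_{l\bar k}$ the last two terms cancel: in a frame diagonalising $q$, they are $\mp\sum_k\mu_k^4h_{k\bar k}$. Finally $\nabla_k\rho_{l\bar k}=\nabla_l\sigma$, and so
\[
-\int\rho_{l\bar k}\nabla_k\nabla_{\bar l}\tau=-\int\sigma\Delta\tau.\qedhere
\]
\end{proof}

\begin{proof}[Proof that (I) implies (II)]
Assume that $X$ is spread and ample, and that $R^h\le0$.

\medskip
{\bf Claim 1:} There is a smooth section $\eta$ of $N_X^*\otimes\overline{\Omega^1_X}$ such that
\[
(\nabla_{u}h)(v,\bar w)=\eta(q(u,v),\bar w)\quad\text{for all } u,v,w\in T_X.
\]

In normal coordinates for $g$ we have $\nabla_{\bar j}\nabla_ih_{k\bar l}=\partial_i\partial_{\bar j}h_{k\bar l}-Q_{i\bar jk\bar p}h_{p\bar l}$ at the origin. If $v$ is asymptotic, the last term vanishes on $v_iv_k$. So \eqref{curv} gives
\[
(\nabla_{\bar v}\nabla_vh)(v,\bar v)=-R^h(v)+|(\nabla_vh)(v,\cdot)|^2_h.
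\]
Fix a point, and apply Lemma \ref{average} with $\lambda_j=\mu_j/\sqrt\sigma$. By \eqref{mom},
\[
\Phi_h=\sigma\,\E\big[-R^h(v)+|(\nabla_vh)(v,\cdot)|_h^2\big]\ge0.
\]
Lemma \ref{int} now forces $\Phi_h\equiv0$. Hence $(\nabla_vh)(v,\cdot)=0$ almost surely. By \eqref{mom} again, the tensors $v\otimes v$, for $v$ in the support of its law, span $\ker q$. Since $\nabla_ih_{k\bar l}$ is symmetric in $i,k$, it factors through the surjection $q:\mathrm{Sym}^2T_X\to N_X$. This is Claim 1.

\medskip
For $a\in\C^{n+1}$, with tangent and normal parts $a^\top$ and $a^\perp$, define a $(0,1)$-form on $X$ by
\[
\beta_a(\bar w)=h(a^\top,\bar w)+\eta(a^\perp,\bar w).
\]

{\bf Claim 2:} The form $\overline{\beta_a}$ is holomorphic.

\medskip
Fix a local holomorphic vector field $w$ on $X$. Consider the function $b:x\mapsto(a\mapsto\beta_a(\bar w_x))$, with values in $(\C^{n+1})^*$. We must show that $\partial b=0$. Let $D$ be the flat connection of $A$. For holomorphic tangent fields $u,v$, Claim 1 gives
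\[
\partial_u\big(b(v)\big)=\partial_u\big(h(v,\bar w)\big)=b\big(q(u,v)+\nabla_uv\big)=b(D_uv).
\]
So $\partial b$ vanishes on $T_X$. We can thus write $\partial b=\alpha\otimes\xi$, where $\alpha$ is a $(1,0)$-form and $\xi$ is a local holomorphic generator of $N_X^*\subset X\times(\C^{n+1})^*$. Apply $\partial$ once more and evaluate on a tangent vector $v$. This gives $\alpha\wedge\xi(q(\cdot,v))=0$ for every $v$. Since $X$ is spread, $q$ has rank at least $\sqrt n\geq 2$. Hence $\alpha=0$, which proves Claim 2.

\medskip
By the Lefschetz hyperplane theorem, holomorphic $1$-forms on $X$ extend uniquely to $A$. So there is a constant sesquilinear form $B$ on $\C^{n+1}$ with $\beta_a(\bar w)=B(a,\bar w)$, and $B$ restricts to $h$ on $T_X$. The Gauss map $X\to(\PP^n)^*$ pulls $\mathcal O(1)$ back to the ample bundle $N_X$. It is therefore finite, and so surjective. Every $a\ne0$ is thus tangent to $X$ somewhere, and $B(a,\bar a)>0$. Hence $B$ is a flat metric.
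\end{proof}

\section{Proof of Theorem \ref{exist}.}\label{s4}

Put $m=n+1$. We give $kL$ a Hermitian metric of constant curvature, and scale the flat metric of $A=\C^m/\Gamma$ accordingly. Around any chosen origin $x\in A$, sections of $kL$ then lift to entire functions $F$, with pointwise norm $|F(z)|e^{-\pi|z|^2/2}$. We take $m$ large, and then $k$ large. The injectivity radius of $A$ tends to infinity with $k$.

Let $H=\pi^{-1}\nabla^{2,0}F$ be the normalised covariant Hessian. In the chart centred at $x$, $H(x)$ is the matrix $\pi^{-1}(\partial_i\partial_jF(0))$. Let $\mathcal N\subset A$ be a maximal $m^{-2}$-separated set.

\begin{lemma}\label{net}
Suppose that, at each point of $\mathcal N$,
\begin{equation}\label{good}
|F|\le m,\qquad \|H\|\ge m/3,\qquad \|H\|_{\op}\le m^{3/4}/10.
\end{equation}
Then every smooth divisor in $|kL|$ close to $\{F=0\}$ is spread.
\end{lemma}

\begin{proof}
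Let $M$ be the maximum of $|F|$ on $A$. By Cauchy's estimates on lines, and polarisation, the holomorphic derivatives of $F$ of order at most $3$ at the origin have operator norm at most $CM$. Also $\nabla_{\bar l}H_{ij}=-\delta_{il}\partial_jF-\delta_{jl}\partial_iF$ there. So $|F|$ and $\|H\|_{\op}$ are $CM$-Lipschitz, and $\|H\|$ is $CM\sqrt m$-Lipschitz. This gives $M\le m+CMm^{-2}$, so $M\le2m$. Consequently, on all of $A$,
\[
\|H\|>m/3-1,\qquad \|H\|_{\op}<m^{3/4}/9.
\]
These inequalities persist for nearby sections. If the zero set is smooth, its second fundamental form is a nonzero multiple of the restriction $H'$ of $H$ to the tangent hyperplane. We have $\|H'\|^2\ge\|H\|^2-2\|H\|_{\op}^2\ge(m/4)^2$, whence $\|H'\|_{\op}\le\frac49m^{-1/4}\|H'\|$.
\end{proof}

By Bertini's theorem, it remains to find one section satisfying \eqref{good}. We show that a Gaussian section does so with positive probability. Since $\mathcal N$ grows with $k$, we use the Lov\'asz local lemma, in the following form \cite[Lemma 5.1.1]{AS}. Let finitely many events $E$ be the vertices of a graph, each being independent of the family of its non-neighbours. Suppose that there are numbers $0\le z_E<1$ with $\Pr(E)\le z_E\prod_{E'\sim E}(1-z_{E'})$. Then with positive probability none of the events occurs.

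\medskip
{\bf The Gaussian section.} Fix $x$. For $|\alpha|\in\{0,2\}$, let $e_\alpha=\pi^{|\alpha|/2}z^\alpha/\sqrt{\alpha!}$. These functions are orthonormal for the weight $e^{-\pi|z|^2}$, and have pointwise norm at most $Ce^{-3|z|^2/2}$. Let $P_\alpha\in H^0(A,kL)$ be the sum of the $\Gamma$-translates of $e_\alpha$. By unfolding, $\langle F,P_\alpha\rangle_{L^2(A)}$ is the coefficient of $e_\alpha$ in the Taylor series of $F$.

As $k\to\infty$, $P_\alpha-e_\alpha$ tends to $0$ on the unit ball. So the Gram matrix of the $P_\alpha$ tends to the identity, uniformly in $x$. For large $k$ we also have $\sum_\gamma e^{-|z+\gamma|^2}\le2$ for all $z$. By Cauchy--Schwarz, the pointwise norm of $P_\alpha$ then satisfies $|P_\alpha|^2\le C\sum_\gamma e^{-2|z+\gamma|^2}$. Therefore
\begin{equation}\label{tail}
\int_{A\setminus B(x,r)}|P_\alpha|^2\le C\int_{|z|\ge r}e^{-2|z|^2}\le C\pi^me^{-r^2}\le e^{-r^2/2}\qquad(r\ge m).
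\end{equation}

Let $W$ be complex Gaussian white noise on the space of $L^2$ sections of $kL$, and let $F$ be its projection to $H^0(A,kL)$. The entries of $(F(x),H(x))$ are the variables $\langle W,P_\alpha\rangle$, multiplied by $\sqrt2$ on the diagonal of $H$. As $k\to\infty$, their law tends in total variation to that of a standard complex Gaussian number and a standard complex Gaussian symmetric matrix. Such a matrix has $\E\|H\|^2=m(m+1)$ and $\E\|H\|_{\op}\le C\sqrt m$. Both norms are $\sqrt2$-Lipschitz functions of its independent coefficients. By Gaussian concentration \cite[\S4.4, \S5.2]{Ve},
\begin{equation}\label{point}
|F(x)|\le m/2,\qquad \|H(x)\|\ge m/2,\qquad\|H(x)\|_{\op}\le m^{3/4}/20
\end{equation}
hold except with probability $\exp(-cm^{3/2})$.

\medskip
{\bf The bad events.} For $x\in\mathcal N$ and $j\ge0$, put $B_j=B(x,2^jm)$, and let $B_{-1}=\emptyset$. Replacing $P_\alpha$ by $\mathbf 1_{B_j\setminus B_{j-1}}P_\alpha$ gives a finite decomposition
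\[
(F(x),H(x))=\sum_{j\geq 0}(F_j,H_j).
\]
For $j\ge1$, let $E_{x,j}$ be the event $|F_j|+\|H_j\|>2^{-j}$. Let $E_{x,0}$ be the event that one of the inequalities
\[
|F_0|\le m-1,\qquad\|H_0\|\ge m/3+1,\qquad\|H_0\|_{\op}\le m^{3/4}/10-1
\]
fails. If none of these events occurs, \eqref{good} holds on $\mathcal N$.

For $j\ge1$, \eqref{tail} shows that each entry of $(F_j,H_j)$ is Gaussian of variance at most $2\exp(-4^jm^2/8)$. Together with \eqref{point}, this gives an absolute $c_0>0$ with
\begin{equation}\label{prob}
\Pr(E_{x,j})\le\exp(-\exp(4^jm))\quad(j\ge1),\qquad \Pr(E_{x,0})\le\exp(-2c_0m^{3/2}).
\end{equation}

The event $E_{x,j}$ depends only on the noise in $B(x,2^jm)$. We join two events when their balls meet, and give $E_{x,j}$ the weight $z_j=\exp(-c_04^jm^{3/2})$. By comparing volumes, a ball of radius $r\ge1$ contains at most $(3rm^2)^{2m}$ points of $\mathcal N$. So, for large $m$, the weights of the neighbours of $E_{x,j}$ add up to at most
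\[
\sum_{l\ge0}(6\cdot2^{j+l}m^3)^{2m}z_l\le4^{jm}.
\]
The hypothesis of the local lemma therefore holds as soon as $\Pr(E_{x,j})\le z_j\exp(-2\cdot4^{jm})$. This follows from \eqref{prob} when $m$ is large, since $4^j>j\log4$. Theorem \ref{exist} is proved, and with it Theorem \ref{main}. \qed

\section{Examples: The Proof of Theorem \ref{ex}.}\label{s5}

\subsection*{The Construction}
We recall it from \cite[\S5]{BC}. Let $d=\dim V$, so that $d<N$. Let $Y\subset\PP^{N+1}$ be the cone over $V$, and $\psi:A\to\PP^{N+1}$ a finite map. For a generic $\gamma\in\mathrm{PGL}_{N+2}$, the manifold $X$ is the blow-up of $\psi^{-1}(\gamma Y)$ at the points over the vertex. It has dimension $d+1$. Projection from the vertex gives a map $X\to V$, and hence an embedding $X\subset A\times V$.

We have to show that there is no nonzero asymptotic vector at a generic point of $X$. A $2$-jet of an immersed curve in projective space will be called \emph{inflected} if it is contained in a line.

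\begin{lemma}\label{flex}
No straight $2$-jet at a generic point of an Abelian variety $V\subset\PP^N$ is inflected.
\end{lemma}

\begin{proof}
We adapt Bott's vanishing argument \cite{Bo}. Write $V=\C^d/\Lambda$. In suitable linear coordinates, the embedding is given by a vector $\Theta$ of theta functions with $\Theta(y+\ell)=c_\ell\, e^{\pi y\cdot\bar\ell}\,\Theta(y)$ for $\ell\in\Lambda$. Let $Z\subset V\times\PP^{d-1}$ be the closed subvariety of pairs $(y,[v])$ such that
\[
\partial_v^2\Theta=2b\,\partial_v\Theta+b'\Theta\quad\text{for some } b,b'\in\C.
\]
Since $\Theta$ and $\partial_v\Theta$ are everywhere independent, $b(y,v)$ is holomorphic. It is homogeneous of degree one in $v$, and $b(y+\ell,v)=b(y,v)+\pi v\cdot\bar\ell$. So $\varphi=b/\pi-v\cdot\bar y$ is $\Lambda$-periodic, and $\bar\partial\varphi=-\sum v_i\,d\bar y_i$.

Suppose that $Z$ dominates $V$. Choose a $d$-dimensional projective manifold $Z'\to Z$ which still dominates $V$. On $Z'$, put $\omega=\sum dy_i\wedge d\bar y_i$ and $\vartheta=|v|^{-2}\sum\bar v_i\,dy_i$. The $(1,0)$-form $\varphi\vartheta$ is well defined, and
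\[
\omega':=\omega-\bar\partial(\varphi\vartheta)=\sum(dy_i-v_i\vartheta)\wedge d\bar y_i-\varphi\sum\bar\partial\Big(\frac{\bar v_i}{|v|^2}\Big)\wedge dy_i.
\]
Both sums vanish when $v_i$ is substituted for $dy_i$. So, at each point, $\omega'$ involves only $d-1$ linear combinations of the $dy_i$, and $(\omega')^d=0$. But Stokes' formula gives $\int_{Z'}(\omega')^d=\int_{Z'}\omega^d\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
The group $\mathrm{PGL}_{N+2}$ has two orbits on the $2$-jets of immersed parametrised curves in $\PP^{N+1}$. The inflected jets form an orbit $J_1$ of dimension $2N+3$. The others form an orbit $J_0$ of dimension $3N+3$.

Let $A^\circ\subset A$ be the \'etale locus of $\psi$. Let $\mathcal A$ be the variety of immersed straight jets in $A^\circ$, mapped to $J_0\cup J_1$ by $\psi$. It is irreducible of dimension $2N+2$. It is not mapped entirely to $J_1$. Otherwise $\psi$ would send each curve $t\mapsto a+tu$ through $A^\circ$ into a line, whereas these curves are Zariski dense in the simple variety $A$. So the part of $\mathcal A$ over $J_1$ has dimension at most $2N+1$.

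Let $V^\circ\subset V$ be the Zariski open set given by Lemma \ref{flex}. Let $Y^\circ$ be the part of the cone, minus its vertex, which lies over $V^\circ$. Let $\mathcal Y$ be the variety of immersed jets in $Y^\circ$ whose projection to $V$ is straight, possibly constant. It has dimension $2d+3$. If such a jet is inflected, its projection is contained in a line, and is therefore constant by the choice of $V^\circ$. So $\mathcal Y\cap J_1$ consists of jets of the rulings, and has dimension $d+3$.

Kleiman's theorem \cite{Kl} says that the fibre product of two varieties over a homogeneous space is empty or has the expected dimension, once one of them is moved by a generic group element. We apply it on each orbit. For generic $\gamma$, the jets in $\mathcal A$ whose image lies in $\gamma\mathcal Y$ form a set of dimension at most
\[
\max\{(2N+2)+(2d+3)-(3N+3),\ (2N+1)+(d+3)-(2N+3)\}=d+1.
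\]
This set is stable under rescaling of the parameter. So its base points lie in a subvariety $S\subset A$ of dimension at most $d$.

A nonzero asymptotic vector of $X\subset A\times V$, at a point over $A^\circ\cap\psi^{-1}(\gamma Y^\circ)$, gives such a jet. Hence there is none over $(A^\circ\cap\psi^{-1}(\gamma Y^\circ))\setminus S$, which is a dense Zariski open subset of $X$. The Gauss equation concludes the proof.
\end{proof}

\begin{remark}
It is also asked in \cite[\S5]{BC} whether $\Omega^1_X$ is always big when $V$ is an arbitrary manifold with a Zariski dense entire curve. It need not be. If $V$ is a hyperplane and $N\ge2$, then $X$ is birational to a smooth ample divisor $X_0\subset A$. The tautological bundle on the $(2N-1)$-dimensional manifold of tangent directions of $X_0$ is pulled back from $\PP^N$, and so is not big.
\end{remark}

\section{Finsler metrics and the proof of Corollary \ref{cor}.}

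Following Wu \cite{Wu}, we measure the holomorphic sectional curvature of a Finsler metric by the supremum of the Gauss curvatures of the discs tangent to a given direction.

\begin{proposition}\label{finsler}
Let $X\subset A$ be a submanifold containing no translate of a nonzero Abelian subvariety. Then $X$ has a smooth strongly convex Finsler metric of negative holomorphic sectional curvature.
\end{proposition}

\begin{proof}
Let $\chi\ge0$ be a smooth function on $A$ with zero set $X$. Let $G(t)=\frac1{4\pi}(|t|^2-1-\log|t|^2)$ on the unit disc $\mathbf D$, extended by $0$. Its Euclidean Laplacian is $\pi^{-1}\mathbf 1_{\mathbf D}-\delta_0$. For $x\in A$ and $|v|=1$, put
\[
\Psi(x,[v])=\int_{\C}G(t)\,\chi(x+tv)\,dA(t).
\]
This function is smooth. If $x\in X$, the Laplacian of $s\mapsto\Psi(x+sv,[v])$ at $0$ is the mean of $\chi$ on $x+\mathbf Dv$. This disc is not contained in $X$, since its Zariski closure is a translated Abelian subvariety. By compactness, the mean is at least some $\kappa>0$.

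Let $f$ be a disc in $X$ with $|f'(0)|=1$, and let $w$ be the part of $f''(0)$ orthogonal to $f'(0)$. The velocity of $(f,[f'])$ at $0$ is $(f'(0),w)$. So there is a constant $K$ such that the Laplacian of $\log|f'|^2+\varepsilon\Psi(f,[f'])$ at $0$ is at least
\[
4|w|^2+\varepsilon(\kappa-K|w|-K|w|^2).
\]
For small $\varepsilon>0$ this is at least $\varepsilon\kappa/2$. The metric $e^{\varepsilon\Psi}|v|^2$ then has negative curvature. It is strongly convex, being a small perturbation of a Hermitian metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
1. The Finsler metric is given by Proposition \ref{finsler}. Hyperbolicity, which is due to Green \cite{Gr}, follows by the Ahlfors--Schwarz lemma. Adjunction and the Gauss equation give the rest.

2. Since $n\ge2$, the quadric $q(v,v)=0$ has a nonzero solution at each point. By Theorem \ref{main}, every K\"ahler metric $h$ with $R^h\le0$ has $R^h(v)=0$ for such $v$.

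3. Let $f:X\to(Z,h_Z)$ be such a map. The K\"ahler metric $h=g+f^*h_Z$ is induced by the graph embedding in $X\times Z$. So $R^h(v)\le R^g(v)+R^{h_Z}(df(v))\le0$. By Theorem \ref{main}, $R^h(v)=0$ for asymptotic $v$, and hence $df(v)=0$. As $q$ has rank at least $2$, the asymptotic vectors span $T_X$. Thus $f$ is constant.
\end{proof}

For a Hermitian metric $h$, the integration by parts in Lemma \ref{int} leaves a term which pairs the torsion of $h$ with the derivative of the Ricci tensor of $g$. We do not know how to control it.

\begin{question}
Do the manifolds of Corollary \ref{cor} carry Hermitian metrics of negative holomorphic sectional curvature? What is the least dimension in which Theorem \ref{main} holds?
\end{question}

\begin{thebibliography}{HLWZ}

\bibitem[AS]{AS} N. Alon, J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem[Bo]{Bo} R. Bott, \emph{Vector fields and characteristic numbers}, Michigan Math. J. 14 (1967), 231--244.

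\bibitem[BC]{BC} K. Broder, F. Campana, \emph{Weakly special manifolds with no rational curves}, arXiv:2410.06402.

\bibitem[De]{De} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997), 285--360.

\bibitem[DT]{DT} S. Diverio, S. Trapani, \emph{Quasi-negative holomorphic sectional curvature and positivity of the canonical bundle}, J. Differential Geom. 111 (2019), 303--314.

\bibitem[Gr]{Gr} M. Green, \emph{Holomorphic maps to complex tori}, Amer. J. Math. 100 (1978), 615--620.

\bibitem[HLWZ]{HLWZ} G. Heier, S. Lu, B. Wong, F. Zheng, \emph{Reduction of manifolds with semi-negative holomorphic sectional curvature}, Math. Ann. 372 (2018), 951--962.

\bibitem[Kl]{Kl} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.

\bibitem[Ko]{Ko} S. Kobayashi, \emph{Hyperbolic manifolds and holomorphic mappings}, Marcel Dekker, 1970.

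\bibitem[Moh]{Moh} J.-P. Mohsen, \emph{Construction of negatively curved complete intersections}, Duke Math. J. 171 (2022), 1843--1878.

\bibitem[Mok]{Mok} N. Mok, \emph{Uniqueness theorems of Hermitian metrics of seminegative curvature on quotients of bounded symmetric domains}, Ann. of Math. 125 (1987), 105--152.

\bibitem[Sa]{Sa} W. Sarem, \emph{Curvature properties and Shafarevich conjecture for toroidal compactifications of ball quotients}, preprint, 2023.

\bibitem[TY]{TY} V. Tosatti, X. Yang, \emph{An extension of a theorem of Wu--Yau}, J. Differential Geom. 107 (2017), 573--579.

\bibitem[Ve]{Ve} R. Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.

\bibitem[WY]{WY} D. Wu, S.-T. Yau, \emph{Negative holomorphic curvature and positive canonical bundle}, Invent. Math. 204 (2016), 595--604.

\bibitem[Wu]{Wu} H. Wu, \emph{A remark on holomorphic sectional curvature}, Indiana Univ. Math. J. 22 (1973), 1103--1108.

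\end{thebibliography}

\end{document}
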